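\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}[main]{Lemma}
\newtheorem*{them}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\Y{\mathscr{Y}}
\def\V{\mathscr{V}}
\def\m{\mathbf{m}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\begin{document}

\title{Finite Fundamental Groups \& the Yamabe Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A simply connected closed manifold of dimension at least five has non-negative Yamabe invariant. It has been an open problem whether this persists for finite fundamental groups. We show that it does not, by constructing a closed spin $6$-manifold with finite fundamental group and negative Yamabe invariant.
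\end{abstract}

The {\em Yamabe invariant} of a closed manifold $M$ of dimension $n\geq 3$ is
$$\Y(M)=\sup_\gamma\inf_{g\in\gamma}\frac{\int_M s_g\,dv_g}{(\int_M dv_g)^{(n-2)/n}},$$
where $\gamma$ runs over conformal classes and $s_g$ is the scalar curvature. It is negative exactly when, for some $\epsilon>0$, no unit-volume metric has $s_g>-\epsilon$. This is much stronger than the absence of positive scalar curvature, since all ways of collapsing $M$ with $s_g\geq -1$ must be excluded too.

In dimension four, Seiberg--Witten theory gives many simply connected manifolds with $\Y<0$ \cite{L}. In higher dimensions, surgery rules these out:

\begin{them}[Petean \cite{Pe}]
Every closed simply connected manifold of dimension $n\geq 5$ has $\Y\geq 0$.
\end{them}

Botvinnik and Rosenberg \cite{BR} extended this to fundamental groups of odd order with abelian Sylow subgroups. The case of a general finite group has remained open. In the other direction, the recent proof \cite{O1} of Gromov's integral inequality for the simplicial volume shows that $\Y<0$ whenever that volume is positive. This criterion needs a non-amenable fundamental group. We will show that a finite group is enough:

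\begin{main}\label{A}
There is a closed spin $6$-manifold $M$ whose fundamental group is a finite $2$-group, and for which $\Y(M)<0$. Its universal cover has $\Y(\widetilde M)>0$.
\end{main}

The obstruction is carried by a mod $2$ homology class.

\begin{main}\label{B}
Let $\Sigma$ be the closed oriented surface of genus two. There are $\epsilon>0$ and a finite $2$-group quotient $Q$ of $\pi_1(\Sigma)$ with the following property. If a closed connected oriented $6$-manifold $M\to BQ^3$ represents the same class in $H_6(Q^3;\ZZ/2)$ as $\Sigma\times\Sigma\times\Sigma$, then $\Y(M)\leq-\epsilon$.
\end{main}

We adapt the first of the two arguments by which Albanese and LeBrun \cite{AL} determined the Yamabe invariants of non-K\"ahler elliptic surfaces. In the first, which follows Schoen and Yau \cite{SY}, a stable hypersurface inherits both a curvature condition and a homologically non-trivial map. We use a version that also keeps track of volume. In the second, due to Kronheimer \cite{K}, a curvature estimate is extracted from {\em approximate} solutions on covers of high degree. This gives the ``mock-monopole classes'' of \cite{AL}. Our ``mock differentials'' echo that name and are likewise approximate, with Bochner's formula in place of the Weitzenb\"ock formula. They lead to an analogue, for scalar curvature, of the Margulis lemma of Kapovitch and Wilking \cite{KW}. We also use graph deformations of metrics, which go back to \cite{SY2} and were recently developed in \cite{O2,MWXYZ}. We prove the versions we need.

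In \S\ref{red} we reduce both theorems to two lemmas. One is proved in \S\ref{desc}. The other is proved in \S\ref{cover}, using the deformations of \S\ref{enl} and the estimates of \S\ref{mock}. Some remaining questions are collected in \S\ref{quest}.

\section{Reduction to Two Lemmas}\label{red}

A {\em weighted metric} is a smooth pair $(g,\mu)$ with $\mu=e^{-f}dv_g$. Write
$$\Ric_\mu=\Ric+\nabla^2f,\qquad S=s+2\tr\nabla^2f-|df|^2,\qquad \nu=e^{-S}dv_g .$$
Thus $S$ is Perelman's weighted scalar curvature \cite{P}. The measure $\nu$ will be our substitute for volume.

\begin{defn}
A finite group is {\sf $k$-small} if none of its subgroups maps onto $(\ZZ/2)^k$. Given a homomorphism from $\pi_1(M)$ to a finite group $\pi$, an open subset of $M$ is {\sf $k$-small} if the fundamental group of each of its components has $k$-small image in $\pi$.
\end{defn}

\begin{defn}
A {\sf $D$-system} on $(M,g)$ is a finite family of $2$-Lipschitz functions $\phi_a\geq0$ such that, at each point, some $\phi_a$ is at least $1$ and at most $D$ of them are positive.
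\end{defn}

\begin{lem}\label{C}
For each $n$ there are integers $k$ and $D$, and for each finite group $\pi$ a constant $C=C(n,\pi)$, with the following property. Let $(M^n,g_0)$ be closed and connected, with a homomorphism $\pi_1(M)\to\pi$. Then $M$ has a weighted metric $(g,\mu)$ with
$$\nu(M)\leq C\int_Me^{-s_{g_0}}dv_{g_0},$$
and a $D$-system on $(M,g)$ for which every set $\{\phi_a>0\}$ is $k$-small.
\end{lem}

Our \v Cech cochains are locally constant functions on the intersections.

\begin{lem}\label{D}
For each $D$ there are $c>0$ and a power $q$ of $2$ with the following property. Let $(M^6,g,\mu)$ be closed, connected and oriented, with a $D$-system. Suppose that some \v Cech $6$-cocycle of the cover $\{\phi_a>0\}$, with values in $\ZZ/q$, takes an odd value on $[M]$. Then $\nu(M)\geq c$.
\end{lem}

It matters that $k$ and $D$ are independent of $\pi$, since $\pi$ will be chosen after $q$. Let $\Gamma=\pi_1(\Sigma)$. A degree-one map $\Sigma\to T^2$ induces $\Gamma\to(\ZZ/q)^2$. The Heisenberg group mod $q$ is a central extension of $(\ZZ/q)^2$ by $\ZZ/q$, and its class evaluates to $\pm1$ on $[\Sigma]$.

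\begin{lemma}\label{group}
Given $k$ and $q=2^r$, the map $\Gamma\to(\ZZ/q)^2$ factors through a finite $2$-group quotient $Q$ such that the pulled-back extension $\widetilde Q\to Q$ has a set-theoretic section $\sigma$ which commutes with conjugation and is a homomorphism on each $k$-small subgroup.
\end{lemma}

\begin{proof}
The pro-$2$ completion $\widehat\Gamma$ is a Demu\v skin group. Its closed subgroups of infinite index are free pro-$2$ groups \cite[I.4.5]{Se}, and its open subgroups are completions of surface groups of genus $\geq2$. Hence two elements that satisfy a non-trivial relation lie in a common copy of the $2$-adic integers $\ZZ_2$. In particular, squaring is injective. Moreover, a closed subgroup that is not procyclic maps onto a free pro-$2$ group of rank two, and so has an open subgroup mapping onto $(\ZZ/2)^k$.

Let $\Gamma_j$ be the induced extension of $\widehat\Gamma$ by $\ZZ/2^j$. We construct continuous sections $\sigma_j$ which commute with conjugation and with $\ZZ_2$-powers, by induction on $j\leq r$. Let $Z\subset\Gamma_j$ be the preimage of $\sigma_{j-1}(\widehat\Gamma)$, and let $\iota$ generate the kernel of $\Gamma_j\to\Gamma_{j-1}$. The profinite group $\widehat\Gamma\times\ZZ_2^\times$ acts on $Z$ by conjugation and powers, with profinite orbit space $\bar Z$.

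Multiplication by $\iota$ acts freely on $\bar Z$. Indeed, suppose $hz^uh^{-1}=\iota z$. This is absurd if $z\in\{1,\iota\}$. Otherwise the images of $h$ and $z$ lie in a copy of $\ZZ_2$, so $u=1$ and $h$ commutes with $z$, which is also absurd. Next, the set $\{z^2: z\in Z\}\subset Z$ is closed and invariant. It misses its $\iota$-translate, because squaring is injective in $\widehat\Gamma$. Its image therefore lies in an open and closed fundamental domain for $\iota$ on $\bar Z$. This domain defines $\sigma_j$.

By continuity, $\sigma_r$ is pulled back from a finite quotient $Q_0$, on whose cyclic subgroups it is a homomorphism. It remains to find a finite quotient $Q\to Q_0$ whose $k$-small subgroups all have cyclic image. If there were none, the offending subgroups would form an inverse system of non-empty finite sets. An element of its limit is a closed subgroup of $\widehat\Gamma$ which is not procyclic, and whose finite quotients are all $k$-small. We have seen that there is no such subgroup.
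\end{proof}

\begin{prop}
Lemmas \ref{C} and \ref{D} imply Theorems \ref{A} and \ref{B}.
\end{prop}

\begin{proof}
Take $k$ and $D$ from Lemma \ref{C} with $n=6$, then $q$ from Lemma \ref{D}, and then $Q$ from Lemma \ref{group}. Set $\pi=Q^3$. Let $M$ be as in Theorem \ref{B}, and let $c_i\in H^2(M;\ZZ/q)$ be the obstruction to lifting the $i$-th $Q$-bundle to $\widetilde Q$. Then $c_1c_2c_3$ is odd on $[M]$.

Given $g_0$, apply Lemma \ref{C}. Over each set $\{\phi_a>0\}$, composing the holonomy with $\sigma$ lifts the $i$-th bundle. This lift is characterized up to isomorphism by having all of its holonomy in the conjugation-invariant set $\sigma(Q)$. The lifts are therefore isomorphic on overlaps. Choosing isomorphisms, we obtain on triple overlaps a \v Cech cocycle representing $c_i$. The product $c_1c_2c_3$ is then represented on the same cover. Lemma \ref{D} gives $\int e^{-s_{g_0}}dv_{g_0}\geq c/C$ for every $g_0$. But if $\Y(M)>-\epsilon$, there is a metric with $s\geq-1$ and volume $\epsilon^3$. This proves Theorem \ref{B}.

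For Theorem \ref{A}, kill the kernel of $\pi_1(\Sigma^3)\to Q^3$ by spin surgeries on circles. These do not change the class in $H_6(Q^3)$. Finally, every closed simply connected $6$-manifold admits positive scalar curvature \cite{GL}.
\end{proof}

\section{Descent via Stable Hypersurfaces}\label{desc}

For a bounded measurable function $U$ on a closed connected $(M,g)$, set
$$\V(g,U)=\inf_\mu\int_Me^U\,d\nu,\qquad \V(M)=\V(g,0).$$
This is a form of the expander entropy of \cite{FIN}.

\begin{lemma}\label{gibbs}
For every $\mu$,
$$-\log\V(g,U)=\inf_{\int\varphi^2d\mu=1}\int\left[4|d\varphi|^2+(S-f-U+\log\varphi^2)\varphi^2\right]d\mu .$$
If $U$ is smooth, there is a unique {\sf optimal} $\mu$ with $S-f=U$. It satisfies $\mu=e^U\nu$ and $\mu(M)=\V(g,U)$.
\end{lemma}

\begin{proof}
With $\psi=\varphi e^{-f/2}$, the integral is $\int[4|d\psi|^2+(s-U+\log\psi^2)\psi^2]dv_g$. So the infimum does not depend on $\mu$. Jensen's inequality
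\begin{equation}\label{jensen}
\int(a+\log\varphi^2)\varphi^2d\mu\geq-\log\int e^{-a}d\mu
\end{equation}
bounds it below by $-\log\int e^Ud\nu$, for every $\mu$. The functional is strictly convex in $\psi^2$, and for smooth $U$ it has a smooth positive minimizer, as in \cite{FIN}. Its Euler--Lagrange equation says that a multiple of $\psi^2dv_g$ has $S-f=U$. For that measure, constant $\varphi$ gives equality. General $U$ follows by approximation.
\end{proof}

A two-sided hypersurface $Z$, weighted by $f|_Z$, has weighted mean curvature $H_\mu=H-\mathsf nf$, where $\mathsf n$ is the unit normal. The Gauss equation reads
\begin{equation}\label{gauss}
S=S_Z+2\Ric_\mu(\mathsf n,\mathsf n)+|\mathrm{II}|^2-H_\mu^2 .
\end{equation}

Let $P_1=S^1\cup_qe^2$, and let $P_{j+1}$ be the unreduced suspension of $P_j$, realized as a polyhedron. Thus $H_j(P_j)=\ZZ/q$.

\begin{prop}\label{descent}
Let $N^j$ be closed, connected and oriented, with $j\leq7$. If an $L$-Lipschitz map $F:N\to P_j$ has $F_*[N]\neq0$, then $\V(N)\geq c(q,L)>0$.
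\end{prop}

\begin{proof}
If $j=1$, the length of $N$ is bounded below, and a constant $\psi$ shows that $\V(N)$ is at least this length.

For $j>1$, let $\mu$ be optimal, so that $S=f$ and $\mu(N)=\V(N)$. Smooth the suspension coordinate of $F$, which takes values in $[-1,1]$, to a $2L$-Lipschitz function $\phi$ with $\pm\frac12$ as regular values. Put $h=-4\pi L\tan\pi\phi$ on $\{|\phi|<\frac12\}$. Then $h^2-2|dh|\geq-C$. Among sets $\Omega$ that differ from $\Omega_0=\{\phi<0\}$ inside this band, minimize
$$\mathrm{Area}_\mu(\partial\Omega)+\int_{\Omega\triangle\Omega_0}|h|\,d\mu .$$
This is one of Gromov's $\mu$-bubble problems. Since $j\leq7$, it has a minimizer with smooth compact boundary $Z$ in the band \cite{Gr,CL}, and $H_\mu=h$ on $Z$. Comparison with $\{\phi<t\}$ for $|t|\leq\frac14$, and the coarea formula, give $\mathrm{Area}_\mu(Z)\leq C\mu(N)$. The second variation and \eqref{gauss} give, with respect to the weighted area,
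$$\int_Z2|d\varphi|^2+S_Z\varphi^2\geq\int_Z(S+h^2-2|dh|)\varphi^2\geq\int_Z(f-C)\varphi^2 .$$
By Lemma \ref{gibbs} and \eqref{jensen}, every component $Z'$ of $Z$ has $\V(Z')\leq C\V(N)$.

Away from its poles, $P_j$ has a Lipschitz projection to $P_{j-1}$. The resulting image of $[Z]$ corresponds to $F_*[N]$ under the suspension isomorphism. Some component therefore has non-zero image, and we apply induction to it.
\end{proof}

\begin{proof}[Proof of Lemma \ref{D}]
We may assume $D\geq7$. By Serre's finiteness theorem, the groups $\pi_i(S^7)$ with $8\leq i\leq D+1$ have a common exponent $e$. Choose a power $q$ of $2$ that does not divide $e^{2D}$. Let $\Phi$ be the homotopy fiber of the $q$-th power map of the unit octonions $S^7$. Then $\Phi$ is $5$-connected, with $\pi_6\Phi=\ZZ/q$. Since power maps commute, the $e$-th power induces a self-map $\theta$ of $\Phi$. By the exact homotopy sequence, $\theta$ multiplies $\pi_6\Phi$ by $e$, and $\theta^2$ kills $\pi_i\Phi$ for $7\leq i\leq D$.

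Let $K$ be the $D$-skeleton of the standard simplicial model of $K(\ZZ/q,6)$. It is a finite complex. Map its $7$-skeleton to $\Phi$ by an isomorphism on $H_6$. Composing with $\theta^2$ kills the obstruction to extending over the next skeleton. Repeating this gives a map $K\to\Phi$ which is non-zero on $H_6$. The natural map from the suspension of $\Phi$ to the mapping cone $S^7\cup_qe^8\simeq P_7$ is an isomorphism on $H_7$. So we get a map $K\times S^1\to P_7$ which is non-zero on the product of $[S^1]$ with any generator of $H_6(K)$. We take it to be Lipschitz on each simplex times $S^1$.

Now form the nerve of the given cover, with one simplex for each component of each intersection. Normalizing the functions $(\phi_a-\frac12)_+$ maps $M$ to a finite subcomplex, of dimension less than $D$. The cocycle maps this subcomplex simplicially to $K$, and $[M]$ goes to a generator of $H_6(K)$. We obtain a map $M\times S^1\to P_7$ which is non-zero on the fundamental class, with Lipschitz constant depending only on $D$. Here $S^1$ has length one, so $\nu(M)\geq\V(M\times S^1)\geq c$ by Proposition \ref{descent}.
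\end{proof}

\section{Two Ways to Enlarge a Metric}\label{enl}

From now on, $\dv$ and $\Delta=\dv\nabla$ are taken with respect to $\mu$.

Fix $R>0$, a smooth function $\phi$, and a smooth $\Theta:\RR\to\RR$ with $\Theta(0)=0$ and $\Theta'>0$. Consider the equation
\begin{equation}\label{cap}
\dv X=\Theta(w-\phi),\qquad X=R\nabla w/W,\qquad W=\sqrt{1+R^2|dw|^2}.
\end{equation}
The graph of $Rw$ in $M\times\RR$ has metric $g'=g+R^2dw^2$ and $H_\mu=-\Theta$. Vertical translation has normal speed $\varphi=1/W$, so
\begin{equation}\label{jac}
-\Delta_{\rm graph}\,\varphi-\left(|\mathrm{II}|^2+\Ric_\mu(\mathsf n,\mathsf n)\right)\varphi=\varphi\,X(\Theta).
\end{equation}
The maximum principle gives uniqueness and $|w|\leq\sup|\phi|$. At a minimum of $\varphi$, \eqref{jac} bounds $X(\Theta)=\Theta'\,X(w-\phi)$ above, and hence bounds $|dw|$. The continuity method therefore produces a smooth solution. We keep the measure $\mu$ fixed, which replaces $f$ by $f+\log W$. Then \eqref{gauss} and \eqref{jac} give
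\begin{equation}\label{jang}
S'=S+|\mathrm{II}|^2+|d\log W|_{g'}^2+\Theta^2+2X(\Theta).
\end{equation}

\begin{lemma}\label{stretch}
Let $L,R,\delta,\Lambda>0$ and $A=R+10L/\delta^2$. For each smooth $\phi$ there is a smooth $w$, with $|w|\leq\sup|\phi|$, such that $g'=g+R^2dw^2$ satisfies
$$\log\frac{d\nu'}{d\nu}\leq A\min\left(R|d\phi|^2,\,2|X\phi|\right)+\frac\Lambda L|d\phi|\,1_{\{|d\phi|>L\}}-\frac\Lambda2\,1_{\{|w-\phi|\geq\delta\}} .$$
If $\Lambda$ is large enough in terms of all the other data, then $|w-\phi|<\delta$ everywhere.
\end{lemma}

Notice that $w$ is $1/R$-Lipschitz for $g'$.

\begin{proof}
Let $\Theta'=A+\tau(\Theta)$, where $\tau$ is smooth and $\min(\Theta^2,\Lambda)\leq4L\tau\leq\min(\Theta^2,2\Lambda)$. Then $\Theta(t)^2\geq\Lambda$ for $|t|\geq\delta$. Since $R\,Xw=W|X|^2\geq\log W$, \eqref{jang} gives
$$S'-S-\log W\geq\Theta^2+(A+\tau)(Xw-2X\phi).$$
Now $2X\phi-Xw\leq\min(R|d\phi|^2,2|X\phi|)$. Also $2\tau|d\phi|\leq\Lambda|d\phi|/L$ everywhere, and $2\tau|d\phi|\leq\Theta^2/2$ where $|d\phi|\leq L$. This proves the inequality. At the extrema of $w-\phi$, \eqref{cap} bounds $|\Theta|$ independently of $\Lambda$, which gives the last assertion.
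\end{proof}

The telescoping in the next proof is suggested by that in \cite{O2}.

\begin{lemma}\label{slow}
Let $\phi_a\geq0$ be finitely many $L$-Lipschitz functions, and let $N(x)$ be the number that are positive at $x$. There are $g'\geq g$ and functions $w_a\geq0$, $1$-Lipschitz for $g'$, such that
$$\phi_a-1\leq w_a\leq\phi_a,\qquad \nu'\leq e^{C(n,L)\sqrt N}\,\nu .$$
\end{lemma}

\begin{proof}
Approximate $\phi_a$ within $\frac14$ by a smooth $2L$-Lipschitz function supported in $\{\phi_a>0\}$. Apply Lemma \ref{stretch} to these functions in turn, with $R=1$, $\delta=\frac14$ and $\Lambda$ large, and take $w_a=(w-\frac12)_+$. The $a$-th step subtracts $X_a\otimes X_a$ from the inverse metric. Hence $\sum|X_a|_g^2\leq n$, and the terms $|X_a\phi_a|$ sum to at most $2L\sqrt{nN}$.
\end{proof}

The second deformation removes most of the negative Ricci curvature. Let $\rho\geq0$ be the least function with
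\begin{equation}\label{ric}
\Ric_\mu\geq-(1+\rho)g .
\end{equation}

\begin{prop}\label{flow}
Let $U$ be continuous, $\V(g_0,U)<v$ and $\delta>0$. There is a weighted metric with $g\geq g_0$, $\;e^U\nu\leq\mu$, $\;\mu(M)<v$ and $\int\rho\,d\mu<\delta$.
\end{prop}

\begin{proof}
We may take $U$ smooth. Write $\V=\V(g,U)$ and $B=\Ric_\mu+\frac12g$, with $\mu$ optimal. Lemma \ref{gibbs} and Perelman's first variation formula \cite{P} give
$$\dot\V=\int\langle B,\dot g\rangle\,d\mu,\qquad\int\langle B,\mathcal L_Yg\rangle\,d\mu=-\int Y(U)\,d\mu ,$$
the latter by diffeomorphism invariance.

Suppose the conclusion fails. We claim that, for $T\leq T_0(n)$, any $g_1$ with $(1-CT^2)g_1>g_0$ and $\V(g_1,U)<v$ can be changed to a metric $\geq(1-CT^2)g_1$ for which $\V$ is smaller by $T\delta/5$. Here $C=C(n)$. If we start with a multiple of $g_0$ slightly larger than $g_0$, and take $T$ small, we can apply the claim more than $5v/(T\delta)$ times. This makes $\V$ negative, a contradiction.

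To prove the claim, consider the forced Ricci--DeTurck flow
$$\partial_tg=\kappa(-2\Ric+\mathcal L_\xi g)+h_t,\qquad 0\leq h_t\leq Tg_1,\qquad0\leq t\leq1,$$
with initial and background metric $g_1$ (compare \cite{Si}). Here $\xi$ is the DeTurck field, and $h_t$ is smooth in space and piecewise constant in time. Divide all metrics by $\kappa$. For small $\kappa$, the background is almost Euclidean on unit balls, and $\eta=(g-g_1)/\kappa$ satisfies
$$\partial_t\eta=g^{ab}\nabla_a\nabla_b\eta+O(|\nabla\eta|^2+T^2)+h_t/\kappa$$
in the rescaled norms. As long as $\|\eta\|_{C^1}\leq\sqrt T$, the maximum principle and interior $W^{2,1}_p$ estimates give $\|\eta\|_{C^{1,1/2}}\leq CT$, and H\"older continuity in time with values in $C^1$. So the flow exists up to time $1$. The maximum principle then gives $g\geq(1-CT^2)g_1$.

In the original scale, $|\xi|+|\nabla^{g_1}g|\leq C\kappa^{-1/2}$. Now $-2\Ric=-2B+g+\mathcal L_{\nabla f}g$, and $\int\langle df,dU\rangle d\mu=\int\tr\nabla^2U\,d\mu$. Hence
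\begin{equation}\label{decay}
\dot\V\leq\int\langle B,h_t\rangle\,d\mu+C(g_1,U)\sqrt\kappa\,\V .
\end{equation}
Fix $\kappa$ so that $C(g_1,U)\sqrt\kappa\,v\leq T\delta/20$.

The metrics on these flows with $\V\leq\V(g_1,U)$ have compact closure $\mathcal K$ in $C^1$. Their scalar curvatures are sums of a function and a divergence, with uniformly H\"older data. Apply the De Giorgi, weak Harnack and Schauder estimates to
$$-4\tr\nabla^2\psi+(s-U+\log\psi^2)\psi=0,\qquad\psi=e^{-f/2}.$$
They bound the optimal $f$ in $C^{1,1/2}$. By uniqueness, $g\mapsto f$ is continuous from $\mathcal K$ to $C^1$. For a fixed smooth $h$, the integral $\int\langle B,h\rangle d\mu$ is thus continuous on $\mathcal K$, after one integration by parts.

Given $g\in\mathcal K$, mollify $(g,f)$. Both $\Ric_\mu$ and $S$ are linear in second derivatives, with $C^1$ coefficients. By Friedrichs' lemma, they commute with mollification up to errors that tend uniformly to zero. After its measure is multiplied by a constant near $1$, the mollified pair thus satisfies the first three conclusions of the proposition. It must then have $\int\rho\,d\mu\geq\delta$. Test its tensor $B$ against an approximation of the projection onto the negative eigenspaces, and move the mollifier onto the test tensor. We get a smooth $h$ with $0\leq h\leq Tg_1$ and $\int\langle B,h\rangle d\mu<-T\delta/4$ at $g$.

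The same $h$ works near $g$. By compactness of $\mathcal K$ and uniform continuity in time, finitely many switches of $h_t$ keep this inequality true on $[0,1]$. The claim follows from \eqref{decay}.
\end{proof}

\section{Mock Differentials on Covers of High Degree}\label{mock}

In this section, norms and integrals refer to $\mu$, and $r=\int\rho$. For bounded $H^1$ one-forms with values in a flat Euclidean bundle, Bochner's formula is
\begin{equation}\label{boch}
\int\langle\nabla\omega,\nabla\omega'\rangle=\int\langle d\omega,d\omega'\rangle+\langle\dv\omega,\dv\omega'\rangle-\Ric_\mu(\omega,\omega').
\end{equation}
Since $\rho$ is only small in $L^1$, this is useless for a differential $du$ on which we have no pointwise bound. We apply it to a substitute.

\begin{defn}
A bounded $H^1$ one-form $\omega$ is a {\sf $\delta$-mock differential} of $u$ if
$\|\omega-du\|^2+\|\dv\omega-\Delta u\|^2+\|d\omega\|^2\leq\delta$.
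\end{defn}

\begin{lemma}\label{scalar}
Let $u$ be a smooth function, let $\Lambda\geq\Lambda_0(n)$, and set
$$\delta=C\Lambda^{-1}\int\left[(1+u^2)|du|^2+(\Delta u)^4\right]+C\Lambda^2r,\qquad C=C(n).$$
Then $u$ has a smooth $\delta$-mock differential with $|\omega|\leq\Lambda$. There are also smooth functions $b$ and $0\leq\zeta\leq1$ such that $\omega=db$ on $\{\zeta>0\}$ and
$$\|db-du\|^2+\|(1-\zeta)\omega\|^2+\Lambda^2\|d\zeta\|^2\leq\delta .$$
If $u$ is odd under a symmetry of $(g,\mu)$, then $b$ and $\omega$ are odd and $\zeta$ is even.
\end{lemma}

\begin{proof}
Replace $u$ by $u/\Lambda$, and put $\epsilon=\Lambda^{-1/2}$. Let a bar denote composition with a smooth odd $1$-Lipschitz function that is bounded by $\epsilon$ and is the identity on $[-\epsilon/2,\epsilon/2]$. Solve \eqref{cap}, with $R=1$, in the form
$$\dv X=y+\overline{\Delta u},\qquad y=w-\bar u .$$
Then $|w|\leq2\epsilon$ and $|\dv X|\leq4\epsilon$. Put $\theta=|X|$ and $\mathcal E=\int\theta^4+\theta^2|\mathrm{II}|^2$. We have $|d\theta|\leq|\mathrm{II}|$ and
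$$\dv\nabla_XX=|\mathrm{II}|^2+\Ric_\mu(X,X)+X(\dv X).$$
Also $\langle\nabla_XX,\nabla\theta^2\rangle\geq0$, because $\nabla\theta^2=2W^{-3}\nabla^2w(X)$, while $\nabla_XX$ is the image of $\nabla^2w(X)$ under a positive operator. Multiplying by $\theta^2$ and integrating gives
$$\int\theta^2|\mathrm{II}|^2\leq\int\dv X\,\dv(\theta^2X)+\int\theta^4+r .$$
Moreover $\int\theta^4\leq\int\theta^2Xw=-\int w\dv(\theta^2X)$, and $|\dv(\theta^2X)|\leq\theta^2(4\epsilon+2|\mathrm{II}|)$. It follows that $\mathcal E\leq C\epsilon^2\|X\|^2+Cr$.

Let $\zeta$ and $\zeta_1$ be smooth functions of $\theta$ which drop from $1$ to $0$ on $[\frac14,\frac13]$ and $[\frac13,\frac12]$ respectively. Set $\omega=\zeta_1dw$ and $b=\zeta_1w$. Each of
$$\omega-X^\flat,\quad db-X^\flat,\quad b-w,\quad\dv\omega-\dv X,\quad d\omega,\quad(1-\zeta)\omega,\quad d\zeta$$
is $O(\theta^2+\theta|\mathrm{II}|)$. Test the equation $\dv(X-\nabla u)=y+\overline{\Delta u}-\Delta u$ against $b-\bar u$. This yields
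$$\|X-\nabla u\|^2+\|y\|^2\leq C\mathcal E+C\epsilon^{-2}\int\left[u^2|du|^2+(\Delta u)^4\right].$$
For small $\epsilon$ we may thus replace $\|X\|^2$ by $\|du\|^2$ in our estimates, at the cost of the last integral. Now multiply $u$, $b$ and $\omega$ by $\Lambda$.
\end{proof}

Let $G=(\ZZ/2)^k$, and let $M'\to M$ be a principal $G$-bundle over a connected $M$. A function on $M'$ with values in a Hilbert space will be viewed as a section $u=(u_\gamma)$ of a flat bundle over $M$. Here $\gamma$ runs over the fiber, and $|u|^2=\sum|u_\gamma|^2$. Until the end of Proposition \ref{quarter}, $C$ depends only on $n$, while $C_k$ may also depend on $k$.

\begin{lemma}\label{vector}
Suppose $|u|\leq1$, $|\Delta u|\leq Ck$, $\|du\|^2\leq E$ and $\|\Delta u\|^2\leq CkE$. If $R\geq1$ and $C_kR^6r\leq E$, then $u$ has a $Ck^2R^{-2}E$-mock differential $\omega$, with finite-dimensional range, such that $|\omega|\leq R$ and $\|\nabla\omega\|^2\leq CkE$.
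\end{lemma}

\begin{proof}
By approximation, let $u$ be smooth with finite-dimensional range. For a random sign vector $\xi$, apply Lemma \ref{scalar} on $M'$ to $\langle u,\xi\rangle$, with $\Lambda=C_kR^2$. Put $\omega_1=\mathbb E[\xi\,\omega_\xi]$. By the inequalities of Bessel and Khintchine, $\omega_1$ is an $R^{-2}E$-mock differential, and $rR^2\sup|\omega_1|^2\leq E$. So \eqref{boch} gives $\|\nabla\omega_1\|^2\leq CkE$.

Let $\beta=\min(|\omega_1|,R)$. Then $\|\beta\dv\omega_1\|^2+\|\beta\,d\omega_1\|^2\leq Ck^2E$. The identity $\int\beta^2\langle\omega_1,du\rangle=-\int\langle\dv(\beta^2\omega_1),u\rangle$ gives $\|\beta\omega_1\|^2\leq CkE$. Next apply \eqref{boch} to $\beta\omega_1$. The terms $|d\beta|^2|\omega_1|^2$ cancel, and $\langle d\beta,d|\omega_1|^2\rangle\geq0$. Since $|d\beta||\omega_1|\leq\beta|\nabla\omega_1|$, we find $\|\beta\nabla\omega_1\|^2\leq Ck^2E$. Thus $\omega_1$, $\nabla\omega_1$ and $\dv\omega_1$ have squared norms at most $Ck^2R^{-2}E$ on $\{|\omega_1|>R\}$. Take $\omega=\beta\omega_1/|\omega_1|$.
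\end{proof}

The next result is the heart of the matter. As in \cite{KW}, the idea is that sheets of a cover which merge at well-separated scales use up orthogonal tangent directions, and only $n$ directions are available.

\begin{prop}\label{quarter}
There is $k=k(n)$ with the following property. Let $z\in H^1(M)$, $\m=\mu\{z<2\}$ and $\mathcal R=r+\|dz\|^2$. Then there is a Hilbert-valued $H^1$ function $v$ on $M'$, with $|v|\leq1$ and $\sum_\gamma v_\gamma=0$, such that
$$\|dv\|^2\leq C_k(\m+\mathcal R),\qquad\mu\{z\leq1,\ |v|\leq\tfrac12\}\leq\tfrac12\m+C_k\mathcal R .$$
\end{prop}

\begin{proof}
{\em The minimizers.} For $t\in[0,\infty)^G$, let $\Ent(t)=-\sum t_\gamma\log(t_\gamma/\sum t)$, and let $\bar t$ be the constant vector with the same sum. For $u\in\RR^G$, put $t_\gamma=u_\gamma^2$ and $h(u)=\Ent(t+\bar t)-|u|^2\log|G|$. Then $h$ is homogeneous of degree two and smooth away from $0$, and
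$$\Ent(t)\leq h(u)\leq\Ent(t)+2|u|^2 .$$
Differentiation gives $\frac12\nabla h=\lambda u$ and $\frac12\nabla^2h=\lambda-B$. Here $\lambda$ is diagonal, $|\lambda|\leq Ck$, $0\leq B\leq4$ and $Bu=0$. For $u=(u^a)$ with values in $L^2[0,1]$, let $h(u)=\int_0^1h(u^a)\,da$.

Let $\phi$ be a smooth function of $z$ which drops from $1$ to $0$ on $[1,\frac32]$. For $j\geq0$, use the metric $4^jg$, keeping $\mu$, and let $u_j$ attain
$$F_j=\min\int|du|^2+h(u)+k(\phi^2-|u|^2)^2 .$$
We may assume $u^a_\gamma\geq0$ and $|u|\leq1$. The functional depends only on the measure $\int\|u^a\|^2\delta_{u^a/\|u^a\|}da$ on the unit sphere of $L^2(M')$. It is lower semicontinuous in that measure, and minimizing sequences are tight by Rellich's theorem. So the minimum is attained.

With $V=2k(\phi^2-|u|^2)$ and $p=V-\lambda$, we have
\begin{equation}\label{EL}
\Delta u=-pu,\qquad|p|\leq Ck,\qquad d(pu)=(p+B)du+u\,dV .
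\end{equation}
By the strong maximum principle, each $u^a$ is positive or zero on each component of $M'$. We discard those $u^a$ which vanish identically. Split each remaining one into the two functions $(u^a\pm\epsilon w^a)/\sqrt2$. Minimality then gives, for bounded $w\in H^1$,
\begin{equation}\label{stab}
\mathcal Q(w):=\int|dw|^2-\langle(p+B)w,w\rangle\geq0 .
\end{equation}
Set $E_j=\|du_j\|^2+C_k2^{-j}\mathcal R$, with $C_k$ large. Note that $\mathcal R$, computed in the metric $4^jg$, is at most $4^{-j}$ times its original value.

\medskip\noindent{\em One scale.} Drop the index $j$. By \eqref{EL},
\begin{equation}\label{one}
\|\Delta u\|^2+\tfrac k2\big\|d|u|^2\big\|^2\leq\int\langle p\,du,du\rangle+CE\leq CkE .
\end{equation}
So Lemma \ref{vector} applies for $1\leq R\leq k^{10}2^{j/8}$. Take $R=k^{10}$, and let $\sigma$ be the real one-form $\langle u,\omega\rangle$. Then $\|\sigma\|^2\leq CE/k$ by \eqref{one}, and $\|\nabla\omega\|^2\leq\|\Delta u\|^2+CE$ by \eqref{boch}. For each positive scalar component of $u$, and the corresponding component of $\omega$, integration by parts gives
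$$\int|\nabla\omega-du\otimes\omega/u|^2=\int|\nabla\omega|^2-p|\omega|^2 .$$
Sum these identities, and use $|u|\leq1$, Cauchy--Schwarz and \eqref{one}. We get
$$\|\nabla\sigma-2\langle du\otimes\omega\rangle\|^2\leq\|\nabla\omega\|^2-\int\langle p\,du,du\rangle+CE\leq CE .$$
Here $\langle\cdot\otimes\cdot\rangle$ contracts only the bundle indices. Pair this tensor with $\langle\omega\otimes\omega\rangle/(L+|\omega|^2)$. The latter has size at most $|\omega|/\sqrt L$, and divergence at most $C(|\nabla\omega|+|\dv\omega|)/\sqrt L$. Since $|\langle\omega\otimes\omega\rangle|^2\geq|\omega|^4/n$, we obtain
$$\int\frac{|\omega|^4}{L+|\omega|^2}\leq C(L^{-1/2}+k^{-1})E .$$
Fix $L=L(n)\geq1$ large. For large $k$, the tensor $T=\langle du\otimes du\rangle/(L+|du|^2)$ then satisfies
\begin{equation}\label{trace}
L\int\tr T\geq\|du\|^2-\tfrac14E .
\end{equation}
We regard such tensors as endomorphisms, in order to compare different scales.

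\medskip\noindent{\em Test fields.} Replace $u$, in this paragraph, by a close smooth approximation with finite-dimensional range. Decompose it as $\sum u_\chi$ by characters of $G$. For a sign vector $\xi$, the component $\langle u_\chi,\xi\rangle$ is an odd function on a double cover of $M$. Apply Lemma \ref{scalar} to it, obtaining $(b,\omega,\zeta)$. Let $\sum$ now denote summation over $\chi$ and averaging over $\xi$. Taking $\Lambda$ large in terms of $k$, we have $\sum\delta\leq k^{-2}E$. With $\epsilon=k^{-2}$, define
$$\vartheta=\frac{b}{\sqrt{b^2+\epsilon^2|\omega|^2}},\qquad X=\frac{\zeta\,\vartheta\,\omega^\sharp}{L+\sum|\omega|^2},\qquad\widehat T=\sum d|b|\otimes X .$$
Both $|b|$ and $X$ descend to $M$. Since $db=\omega$ wherever $X\neq0$, the tensor $\widehat T$ is symmetric and non-negative, with trace at most $1$.

Integrating the divergence of $\epsilon|\omega|\arctan(b/\epsilon|\omega|)\,\omega$ gives
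$$\int(1-\vartheta^2)\langle db,\omega\rangle\leq C\epsilon\int|\omega|\,(|\nabla\omega|+|\dv\omega|).$$
Also $\sum\|\nabla\omega\|^2\leq CkE$ by \eqref{boch}, and $\vartheta\omega$ is a $C/\epsilon$-Lipschitz function of $(b,\omega)$. Consequently
\begin{equation}\label{test}
\begin{gathered}
\|\widehat T-T\|_{L^1}\leq CE/k,\qquad\sum|X|^2\leq1,\qquad\sum\|db\|^2\leq CE,\\
\sum\|\nabla X\|^2+\|\dv X\|^2\leq Ck^5E .
\end{gathered}
\end{equation}
Finally, $\mathrm{sgn}(b)X$ is also in $H^1$. So for every bounded real $H^1$ one-form $\sigma$,
\begin{equation}\label{lapb}
\left|\sum\int\langle d|b|,d(\sigma(X))\rangle\right|=\left|\sum\int\mathrm{sgn}(b)\,\sigma(X)\dv\omega\right|\leq C\sqrt{kE}\,\|\sigma\| .
\end{equation}

\medskip\noindent{\em Two scales.} Let $i<j$ and $\ell=2^{j-i}$. We claim that
\begin{equation}\label{two}
\int\langle\widehat T_i,T_j\rangle\leq k^C\ell^{-1/16}(E_i+E_j).
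\end{equation}
Work in the metric $4^jg$. Take the test fields of scale $i$, and rename $\ell|b|$ and $X/\ell$ as $b$ and $X$. The last bound in \eqref{test} gains a factor $\ell^{-2}$, and \eqref{lapb} gains a factor $\ell^{-1}$. The other bounds are unchanged. Let $u=u_j$, let $\omega$ be its mock differential with $R=\ell^{1/8}$, and put $w=\omega(X)$. Then $\sum\|dw\|^2\leq k^C(E_i+E_j)$. Write $\approx$ for equality up to $k^CR^{-1}(E_i+E_j)$.

For $Y=\omega^\sharp$, the field $[X,Y]+Y\dv X-X\dv Y$ is divergence-free. Also $[X,Y]=\nabla w+O(|d\omega||X|+R|\nabla X|)$. Pairing with $\nabla w$, and then using \eqref{EL}, we get
\begin{align*}
\sum\|dw\|^2&\approx\sum\int\langle\dv\omega,Xw\rangle\approx\sum\int\langle X(pu),w\rangle\\
&\approx\sum\int\langle(p+B)w,w\rangle-4k\langle u,Xu\rangle^2 .
\end{align*}
Thus $\sum\mathcal Q(w)\leq k^CR^{-1}(E_i+E_j)$. On the other hand, \eqref{EL} and $Bu=0$ give $\mathcal Q(bu)=\int|u|^2|db|^2$ and
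$$\mathcal Q(bu,w)=\int\langle db,d\langle u,w\rangle\rangle-2\langle du(\nabla b),w\rangle .$$
By \eqref{lapb}, the first term sums to $\approx0$. Since $\widehat T_i$ is bounded, we may replace $\omega$ by $du$ in the sum of the second. So $\sum\mathcal Q(bu,w)\approx-2\int\langle\widehat T_i,\langle du\otimes du\rangle\rangle$. By \eqref{stab}, the Cauchy--Schwarz inequality holds for $\mathcal Q$, and \eqref{two} follows.

\medskip\noindent{\em Summation.} Let $T_j'$ equal $T_j$ where $|\widehat T_j-T_j|\leq\tr T_j/(4n)$, and zero elsewhere. For large $k$, \eqref{trace} and \eqref{test} give
\begin{equation}\label{low}
E_j\leq2L\int\tr T_j'+C_k2^{-j}\mathcal R .
\end{equation}
Sum over $0\leq j\leq j_0$, and put $\tau=\sum\tr T_j'$ and $\mathbf E=\sum E_j$. For any $J$,
$$\frac{\tau^2}n\leq\Big|\sum T_j'\Big|^2\leq(2J+1)\tau+\frac{\tau^2}{4n}+2\sum_{j>i+J}\langle\widehat T_i,T_j\rangle .$$
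Taking $J=C\log k$ and using \eqref{two}, we get $\int\tau^2\leq C\,\mathbf E\log k$.

Where $\phi=0$, \eqref{EL} gives $\frac12\Delta|u_j|^2\geq|du_j|^2$. A cutoff in $z$ therefore bounds the integral of $|du_j|^2$ over $\{z\geq2\}$ by $C4^{-j}\mathcal R$. Hence \eqref{low} gives $\mathbf E\leq C(\m\,\mathbf E\log k)^{1/2}+C_k\mathcal R$, so that
$$\mathbf E\leq C\,\m\log k+C_k\mathcal R .$$

Now $F_{j-1}\leq F_j+3E_j$. Moreover $\limsup F_j\leq2\m$: take functions $\zeta_a$ supported in balls, with $\sum\zeta_a^2=1$, and put each $\phi\zeta_a$ on a single sheet. Therefore $F_0\leq C\,\m\log k+C_k\mathcal R$.

Let $\bar u$ be the fiber average of $u=u_0$, and set $v=u-\bar u$. A unit vector in $\RR^G$ has at most $|G|^{1/2}$ entries with $u_\gamma^2\geq|G|^{-1/2}$, and the squares of the others sum to at most $2h(u)/\log|G|$. Hence
$$|\bar u|^2\leq2|G|^{-1/2}|u|^2+4h(u)/\log|G| .$$
Where $z\leq1$ and $|v|\leq\frac12$, either $|u|^2\leq\frac34$ or $|\bar u|^2\geq\frac12$. In both cases the integrand of $F_0$ is at least $k/C$. This set therefore has measure at most $C\,\m\,k^{-1}\log k+C_k\mathcal R$. Take $k$ large.
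\end{proof}

From now on $k=k(n)$ is fixed, and ``small'' means $k$-small.

\begin{lemma}\label{bern}
Suppose $\mu(M)\leq1$ and $\Ric_\mu\geq-(\frac14+\rho)g$, with $\rho\geq0$ and $r=\int\rho$. Let $u$ be smooth, with $|u|\leq1$, and put $w=(1-\Delta)^{-2}u$. Then $|w|\leq1$ and $|\Delta w|\leq2$, and both $\|w-u\|$ and $\|dw\|$ are at most $\|du\|$. Moreover $\mu\{|dw|>4\}\to0$ as $r\to0$, uniformly in all other data.
\end{lemma}

\begin{proof}
The first assertions follow from the maximum principle and the spectral theorem. Let $w_1=(1-\Delta)^{-1}u$, and let $\omega$ be the mock differential of $w$ from Lemma \ref{scalar}, with $\Lambda\to\infty$ and $\Lambda^2r\to0$. Let $\beta$ be a smooth function of $|\omega|^2+w_1^2$ which increases from $0$ to $1$ on $[7,8]$. Formula \eqref{boch} with $\omega'=\beta\omega$, together with $\Delta w=w-w_1$, gives
$$\tfrac12\int\langle d\beta,d|\omega|^2\rangle\leq\int\beta\left(\langle\omega,dw_1\rangle-\tfrac34|\omega|^2\right)+o(1).$$
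Also $\frac12\int\langle d\beta,d(w_1^2)\rangle\leq\int\beta(2-|dw_1|^2)$. The left sides have non-negative sum, so $\int\beta(\frac12|\omega|^2-2)\leq o(1)$. Since $|\omega|^2\geq6$ wherever $\beta>0$, we get $\int\beta=o(1)$.
\end{proof}

\begin{prop}\label{piece}
Let $\widetilde M\to M$ be a connected Galois cover with finite group $\pi$. There is $C=C(n,\pi)\geq1$, and for each $\epsilon>0$ a number $\delta(n,\pi,\epsilon)>0$, with the following property. Suppose that $\mu(M)=1$ and $r\leq\delta$, and that a Lipschitz function $z$ satisfies
$$\m:=\mu\{z<2\}\geq\epsilon,\qquad\int_{\{2\leq z\leq4\}}(1+|dz|^2)\leq\m .$$
Then there are an orthogonal representation $\mathsf E$ of $\pi$ of dimension at most $C$, a smooth equivariant map $\mathbf w:\widetilde M\to\mathsf E$, and an orbit $O\subset\mathsf E$, such that:
\begin{itemize}
\item the points of $O$ have small stabilizers, and are at least $30$ apart;
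\item $|\mathbf w|+|\Delta\mathbf w|\leq C$, $\;\|d\mathbf w\|^2\leq C\m$, and $\mu\{|d\mathbf w|>C\}\leq\epsilon$;
\item $\mu\{z<2,\ \dist(\mathbf w,O)\leq1\}\geq\m/C$.
\end{itemize}
\end{prop}

\begin{proof}
Let $H\subset\pi$ be a subgroup that maps onto $G$. We apply Proposition \ref{quarter} repeatedly over $\widetilde M/H$. Start with $z_0=\min((z-2)_+,2)$. Given $z_i$, let $v_i$ be the resulting function, and put $z_{i+1}=\max(2z_i,4|v_i|)$. At each step we first multiply the metric by a large constant, depending only on $n$, $\pi$ and $i$, to make $\mathcal R$ small compared with $\m$. Then
$$\mu\{z_i<2\}\leq2|\pi|(3/4)^i\,\m .$$
Where $z<2$ and $z_l\geq2$, the direct sum $v_H=v_0\oplus\dots\oplus v_{l-1}$ has norm at least $2^{-l}$. Choose $l=l(\pi)$ so that this bound holds, for every $H$ and on every sheet, over nine tenths of $\{z<2\}$.

Regard $v_H$ as a function on $\widetilde M$ with zero average on each $H$-orbit. Pair it with a standard Gaussian vector to get a real function $u_H$. The map $\mathbf u(x)=(u_H(\gamma x))_{H,\,\gamma\in\pi}$ is equivariant, with values in a sum $\mathsf E$ of regular representations. For a suitable outcome, $\|d\mathbf u\|^2\leq C\m$, and over half of $\{z<2\}$ the value of $\mathbf u$ lies in the compact set
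$$\mathcal K=\{y:\ |y|\leq C,\ \dist(y,\mathsf E^H)\geq1/C\text{ for every such }H\}.$$
All points of $\mathcal K$ have small stabilizers. Cover $\mathcal K$ by finitely many open balls $B(y,r_y)$, where $y\in\mathcal K$ and distinct points of $\pi y$ are at least $30r_y$ apart.

Truncate the coordinates of $\mathbf u$ at height $C$, and smooth them. Apply Lemma \ref{bern} to them, after multiplying the metric by a large constant depending on $n$ and $\pi$. The resulting map takes values in the translates of our balls over a quarter of $\{z<2\}$. One of the balls accounts for a definite fraction of this measure. Divide by its radius.
\end{proof}

\section{Construction of the Cover}\label{cover}

We now prove Lemma \ref{C}. We may assume that $\pi_1(M)\to\pi$ is onto. Fix $v>0$, and say that a weighted metric {\em affords} a function $U$ if $\int e^Ud\nu<v$. The plan is to cover more and more of $M$ by small sets, while affording a larger and larger constant on what is left. That constant will eventually pay for any cover of the remainder.

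Fix continuous non-increasing functions $\beta$ and $\alpha$ which drop from $1$ to $0$ on $[1,2]$ and on $[4,5]$ respectively.

\begin{lemma}\label{step}
There are $L\geq1$ and $\epsilon>0$, depending only on $n$ and $\pi$, with the following property. Let $V$ be continuous, $z$ be $L$-Lipschitz, $a\geq1$ and $b\geq0$. Suppose that $(g,\mu)$ affords $U=V+a\alpha(z)+b\beta(z)$. Then there is a weighted metric with $g'\geq g$ which affords
$$V+(a-1)\alpha(z')+(b+1+\epsilon)\beta(z'),\qquad z'=\max(z,\psi),$$
where $\psi$ is $L$-Lipschitz for $g'$ and $\{\psi>-1\}$ is small.
\end{lemma}

\begin{proof}
Let $C$ be as in Proposition \ref{piece}. We will choose $R$ small in terms of $C$, set $L=1+1/R$, and then choose $\epsilon$ small. Fix $v'$ with $\int e^Ud\nu<v'<v$. Fix smooth functions $\zeta_i$, supported in balls, with $\sum\zeta_i^2=1$.

By Proposition \ref{flow}, after enlarging $g$ we may assume that $e^U\nu\leq\mu$ and $\mu(M)<v'$, and that $\int\rho\,d\mu$ is as small as we please. This smallness will be specified last. Enlarging $g$ preserves the bounds on $dz$ and $d\zeta_i$.

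Put $\Omega=\{z<2\}$, $\Omega'=\{2\leq z\leq4\}$ and $\m=\mu(\Omega)$. Whatever $\psi$ is, the new function to be afforded is at most $U+\epsilon1_\Omega-1_{\Omega'}$. If $\m\leq(1+L^2)\mu(\Omega')$, or if $\m\leq v-v'$, this is already afforded, and $\psi$ can be a very negative constant.

Otherwise Proposition \ref{piece} applies to $\mu/\mu(M)$. Put
$$Z=\{|d\mathbf w|>C\},\qquad\Omega_0=\Omega\cap\{\dist(\mathbf w,O)\leq1\},$$
$$U_1=U+\epsilon1_\Omega-1_{\Omega_0}+(R+40C)R\,|d\mathbf w|^21_{M\setminus Z}.$$
Since $\|d\mathbf w\|^2\leq C\m$ and $\mu(\Omega_0)\geq\m/C$, we have $\int e^{U_1-U}d\mu\leq\mu(M)$ once $R$ and $\epsilon$ are small.

The bounds on $\mathbf w$ and $\Delta\mathbf w$ give Caccioppoli's inequality $\int\varphi^2|d\mathbf w|^2\leq C'\int|d\varphi|^2+\varphi^2$. Hence, for any $K>0$ and $0<\eta<1$,
$$\int K|d\mathbf w|1_Z\,\varphi^2\leq\int|d\varphi|^2+(\eta+C_{K,\eta}1_Z)\varphi^2 .$$
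Since $S-f\geq U$, Lemma \ref{gibbs} and \eqref{jensen} yield
$$\V(g,\,U_1+\eta+K|d\mathbf w|1_Z)\leq\int\exp(U_1-U+2\eta+C_{K,\eta}1_Z)\,d\mu .$$
Fix $\eta$ with $e^{3\eta}v'<v$. For any preassigned $K$, the right side is less than $v$ when $\mu(Z)$ is small enough. After changing the measure, we therefore afford $U_1+\eta+K|d\mathbf w|1_Z$.

We now make three enlargements. The first two use Lemma \ref{stretch} with a common $\Lambda$.

First apply that lemma to a smoothing of $\dist(\mathbf w,O)$, with gradient threshold $C$, tolerance $\frac12$, and our $R$. We get a $1/R$-Lipschitz function $w$, within $1$ of $\dist(\mathbf w,O)$ outside an exceptional set. Off $Z$, the cost is the last term of $U_1$.

Next trivialize the flat bundle near the support of each $\zeta_i$, and apply the lemma to the coordinates of the $\zeta_i\mathbf w$. Use a small tolerance, and then a value $R'$ of the parameter so small that the total cost off $Z$ is at most $\eta$. Multiply the results by $\zeta_i$ and add them. This gives an equivariant $L'$-Lipschitz map $\mathbf w'$, with $|\mathbf w'-\mathbf w|\leq1$ outside an exceptional set. Here $L'$ does not depend on $\Lambda$, or on how small $\int\rho\,d\mu$ was made.

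Finally, the function $y=(\dist(\mathbf w',O)-w-2)_+$ vanishes outside the exceptional sets. Lemma \ref{slow} gives a $1$-Lipschitz $y'$ with $(y-1)_+\leq y'\leq y$. Its cost is a constant $C(n,L+L')$, incurred only on those sets.

On those sets we have gained $\Lambda/2$. Choose $\Lambda\geq2C(n,L+L')+2$. Then choose $K$ to cover the costs on $Z$, and then the smallness of $\int\rho\,d\mu$. The final weighted metric affords the function equal to $U_1+1$ on the exceptional sets and to $U_1$ elsewhere.

Put $\psi=7-w-y'$. If $\psi>-1$, then $\dist(\mathbf w',O)<11$. So the monodromy of each component of $\{\psi>-1\}$ fixes a point of $O$, and this set is small. At non-exceptional points of $\Omega_0$ we have $\psi\geq5$, so the new function equals $V\leq U-1\leq U_1$. Everywhere it is at most $U+\epsilon1_\Omega$. It is therefore afforded.
\end{proof}

We will dispose of remainders as follows. Fix Lipschitz functions $\chi_i\geq0$ on $(M,g_0)$, with $\max\chi_i\geq1$, that are positive on the open stars of a triangulation. Let $g\geq g_0$, and let $y\geq0$ be $1$-Lipschitz for $g$. Applying Lemma \ref{slow} to the functions $2\min(\chi_i,y)$ gives:

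\begin{quote}
$(*)$ At a cost of at most $\sigma_*1_{\{y>0\}}$, we obtain $1$-Lipschitz functions, positive on small sets, whose maximum is at least $1$ on $\{y\geq1\}$. At most $n+1$ of them are positive at any point. The constant $\sigma_*$ depends on $g_0$, but not on $g$ or $y$.
\end{quote}

\begin{proof}[Proof of Lemma \ref{C}]
{\em A cover by small sets.} Let $C_1=C(n,6L)$ be the constant of Lemma \ref{slow}, and fix an integer $l\geq(C_1+2)/\epsilon$. Set $v=e^{l+3}\int e^{-s_{g_0}}dv_{g_0}$. Then $(g_0,dv_{g_0})$ affords $V+\sigma\alpha(z)$, with $V=0$, $z=-1$ and $\sigma=l+2$.

Given such data, perform the following round. Replace $V$ by $V+\alpha(z)$, and $\sigma$ by $\sigma-1$. Apply Lemma \ref{step} $l$ times, starting with $a=\sigma$ and $b=0$. At each application, record the function $\min(\psi+1,4-z)_+$. Then apply Lemma \ref{slow} to $6(1-z)_+$, obtaining $w$, and replace $z$ by $5-w$.

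The new set $\{z<5\}$ lies in the previous set $\{z<1\}$, where the cost $C_1$ is also incurred. So at the end of the round we afford $V+\sigma\alpha(z)$, with $\sigma$ one larger than at its start. The new set $\{z\geq0\}$ lies in the previous one. It follows inductively that the recorded functions have maximum at least $1$ on $\{z\geq0\}$. They are $L$-Lipschitz and positive on small sets, and at most $lV(x)$ of them are positive at $x$.

Once $\sigma\geq\sigma_*$, apply $(*)$ with $y=(1-z)_+$. We now afford $V$, and have functions $\phi_a$ with $\max\phi_a\geq1$ on all of $M$. Apply Lemma \ref{slow} to the $10\min(\phi_a,1)$. We get $1$-Lipschitz functions $x_a\geq0$, positive on small sets, with $\max x_a\geq9$. The number $N$ of positive ones is at most $lV+n+1$. Both $N^{2/3}$ and the cost of this last step are bounded by sublinear functions of $V$. Hence
\begin{equation}\label{mult}
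\int\exp\left(N^{2/3}+\sigma1_{\{N>0\}}\right)d\nu\leq C(n,\pi)\,v
\end{equation}
holds with $\sigma=0$.

\medskip\noindent{\em Bounding the multiplicity.} We break ties by random shifts, a device familiar from graph partitioning \cite{MPX}. Let $d=d(n)$ be large. Suppose we have $1$-Lipschitz functions $x_a\geq0$ satisfying \eqref{mult}, with $\max x_a\geq9$ on a set $A$. Initially $A=M$. Let $y$ be the $(d+1)$-st largest of the $x_a$, taken to be $0$ if there are too few. Record the functions
$$\min(x_a-y,\ 7-y)_+ .$$
They are $2$-Lipschitz, and at most $d$ are positive at any point. They vanish on $\{y\geq7\}$, and their maximum is at least $1$ on $A\cap\{y\leq6\}$.

Let the $\xi_a$ be independent and uniform in $[0,\frac12]$. Put
$$\tilde x_a=10\min\left(1+10^3\big(x_a+\xi_a-\max_b(x_b+\xi_b)\big),\ \ y-5,\ \ \max_bx_b-8\right)_+ .$$
Then $\max\tilde x_a=10$ on $A\cap\{y\geq6\}$. Where $\tilde x_a>0$, we have $x_a>7$ and $y>5$. So the number $\widetilde N$ of positive $\tilde x_a$ is at most $N$, and vanishes where $N\leq d$.

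If $\widetilde N>1+N/2$ at a point, then one of the $N$ shifted values is within $10^{-3}$ of more than $N/2$ others. This has probability at most $N2^N(0.004)^{N/2}\leq e^{-N}$. Let $C_n$ be the constant of Lemma \ref{slow} for the $\tilde x_a$. If $d$ is large in terms of $n$, then wherever $N>d$,
$$\mathbb E\exp\left(1+\widetilde N^{2/3}+C_n\widetilde N^{1/2}\right)\leq\exp N^{2/3}.$$
Integrate this, and choose the $\xi_a$ so that the integral is at most its mean. Apply Lemma \ref{slow} to the $\tilde x_a$. We obtain new functions $x_a$ which satisfy \eqref{mult} with $\sigma+1$, and have maximum at least $9$ on the new set $A\cap\{y\geq6\}$.

Repeat until $\sigma\geq\sigma_*$, and then apply $(*)$ with $\max x_a$ in place of $y$. Let $y_j$ be the function $y$ of round $j$. The functions recorded in rounds $j+2$ and later vanish outside $\{y_{j+1}>5\}$. This set lies in $\{y_j>7\}$, where those of round $j$ vanish. So the functions recorded in this stage, together with those from $(*)$, form a $D$-system with $D=2d+n+1$. They are positive on small sets, and $\nu(M)\leq C(n,\pi)v$.
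\end{proof}

This completes the proofs of Theorems \ref{A} and \ref{B}.

\section{Remaining Questions}\label{quest}

Lemma \ref{C} holds in every dimension, but we have proved Theorem \ref{A} only in dimension six. There are two reasons. Proposition \ref{descent} is applied to $M\times S^1$, and uses the regularity of minimizing hypersurfaces, so it needs $n\leq6$. Lemma \ref{group} supplies only classes of degree two, so $n$ must be even. It is natural to expect examples in every dimension $n\geq5$.

The group $Q$ comes from a compactness argument, and we have no bound on its order. It would be interesting to know which finite groups force $\Y\geq0$ in dimensions $n\geq5$. In particular, our test fields use the fact that the characters of $(\ZZ/2)^k$ are real, and we have not treated groups of odd order.

Finally, our examples have zero simplicial volume, and each of their metrics has zero volume entropy. So neither invariant can give an upper bound for the negative part of $\Y$ in dimension six. What topological quantity does?

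\end{document}
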